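\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{df}[thm]{Definition}
\DeclareMathOperator{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Sparse Linear Programs]{On the Smoothed Complexity of Sparse Linear Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the condition number of an arbitrary linear program with $m$ constraints and $d$ variables, and the number of simplex pivots needed to solve it, after a sparse random perturbation. Gaussian noise of size $\sigma$ is added to the right-hand side, and to each entry of the constraint matrix only with probability $p$. If $pd\ge C\log m$, both quantities are polynomial in $m$ and $1/\sigma$ with high probability. For the condition number this sparsity is optimal up to a constant factor when $m$ is polynomial in $d$. If $pd\ge C\sqrt d\log m$, the expected number of pivots is polynomial as well.
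\end{abstract}
\maketitle

\section{Introduction}

Smoothed analysis has become the standard explanation for the speed of the simplex method. Spielman and Teng \cite{ST} proved that any linear program
\begin{equation}\label{lp}
\max\ \ip cx\quad\text{subject to}\quad Ax\le b,\qquad A\in\R^{m\times d},
\end{equation}
is solved in polynomially many expected pivots once Gaussian noise of size $\sigma$ is added to every entry of $A$ and $b$. Their estimate was improved by Vershynin \cite{Ver}, by Dadush and Huiberts \cite{DH}, and by Huiberts, Lee and Zhang \cite{HLZ}. Bach and Huiberts \cite{BH} reached the bound $O(\sigma^{-1/2}d^{11/4}\log^{7/4}m)$. In the same model Blum and Dunagan \cite{BD} treated the perceptron algorithm, and Dunagan, Spielman and Teng \cite{DST} showed that Renegar's condition number \cite{Ren} is polynomial with high probability.

In all these works the perturbed matrix is dense, while linear programs met in practice are sparse. Spielman and Teng pointed out this weakness and asked for an analysis that respects sparsity. They suggested perturbing only the nonzero entries. Under such noise, however, the condition number can remain exponential \cite{DST}, and so can the running time of Bland's rule \cite{BBHK}. Bach, Black, Huiberts and Kafer \cite{BBHK} list sparsity first among the limitations of smoothed analysis, and record that no other sparse model had been proposed. They perturb only the right-hand side, as Kelner and Spielman \cite{KS} had done, and bound the number of pivots in terms of the mean width of the feasible set. This width can be exponential, as for
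\[
0\le x_1\le1,\qquad 0\le x_{j+1}\le 2x_j+1\quad(1\le j<d),
\]
so that bound is not polynomial for all inputs. For square linear systems, noise at random sparse positions was studied by Tao and Vu \cite{TV}, who obtain a polynomial condition number with $d^{\alpha}$ noisy entries per row, $\alpha>0$. Shah, Srivastava and Zeng \cite{SSZ} obtain a quasi-polynomial one with polylogarithmically many.

We show that logarithmically many noisy entries per row, at random positions, suffice for linear programming. Nothing beyond the usual normalization is assumed about the initial program, and a sparse program stays sparse.

Let $m\ge d\ge2$. Fix $\bar A=(\bar a_{ij})$, $\bar b$ and $c$ such that the rows of $(\bar A,\bar b)$ have Euclidean norm at most $1$ and $\|c\|_2=1$. We consider the program \eqref{lp} with
\begin{equation}\label{model}
a_{ij}=\bar a_{ij}+\sigma\xi_{ij}g_{ij},\qquad b_i=\bar b_i+\sigma g_i,\qquad 0<\sigma\le\frac1{2\sqrt{d+1}}.
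\end{equation}
Here $g_{ij},g_i$ are standard Gaussian, $\xi_{ij}$ are Bernoulli with $\E\xi_{ij}\ge p>0$, and all these variables are independent. The means of the $\xi_{ij}$ may differ, so one may in addition perturb every nonzero entry. As in \cite{ST}, the objective is not perturbed, and bounds on the variables count as rows of $A$. We write $a_i$ for the rows of $A$, $\one$ for the vector of ones, and $C,C_0,C_1$ for absolute constants. The value of $C$ may change from line to line.

For a matrix $H$ with rows $h_i$ put
\[
\nu(H)=\max_{\|x\|_2=1}\ \min_i\ \ip{h_i}x .
\]
The system $Hx>0$ is solvable if and only if $\nu(H)>0$, and $|\nu(H)|$ measures its distance to ill-posedness; see \cite{CC}.

\begin{thm}\label{margin}
Let $m,n\ge1$ and $0<\sigma\le1/(2\sqrt n)$. Let $a_1,\dots,a_m\in\R^n$ have entries $\bar a_{ij}+\sigma\xi_{ij}g_{ij}$ as above, with $\|\bar a_i\|_2\le1$. Let $H$ consist of these rows and, possibly, one further deterministic unit row $a_0$. Then for every $\varepsilon>0$
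\[
\Pr\{|\nu(H)|\le\varepsilon\}\le 384\,m^{5/2}n^{7/4}\frac{\sqrt\varepsilon}{\sigma}+(3m+4n)e^{-pn/16}.
\]
\end{thm}

Our main results concern a two-phase shadow vertex simplex method with artificial bounds, described in Section \ref{s:alg}. It does not use $p$ or $\sigma$. Almost surely it returns an exact optimal solution of \eqref{lp}, or a certificate of infeasibility or unboundedness.

\begin{thm}\label{whp}
Let $\delta\in(0,1)$ and suppose that
\begin{equation}\label{pd}
pd\ge16\log(64m/\delta).
\end{equation}
Then, with probability at least $1-\delta$, the method makes at most $C(md)^{12}(\sigma\delta)^{-5}$ pivots.
\end{thm}

To bound the expectation we add a safeguard. The Random-Facet algorithm of Kalai \cite{Kal} and of Matou\v sek, Sharir and Welzl \cite{MSW} solves every program \eqref{lp} in an expected number of steps bounded by $\exp\{C\sqrt{d\log m}+C\log m\}$, and hence by $F:=\exp\{C_0\sqrt d\log m\}$. The \emph{safeguarded method} switches to Random-Facet if it has not finished after $F$ pivots.

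\begin{thm}\label{mean}
There is an absolute constant $C_1$ such that, if
\begin{equation}\label{pd2}
pd\ge C_1\sqrt d\,\log m,
\end{equation}
then the safeguarded method makes at most $C(md)^4\sigma^{-2}\log^2(1/\sigma)$ pivots in expectation.
\end{thm}

Thus the simplex method has polynomial smoothed complexity in the original sense of \cite{ST} when only a vanishing fraction of the matrix is perturbed. Between \eqref{pd} and \eqref{pd2} we prove a bound only in probability. The exponents have not been optimized and are larger than the best ones known for dense noise.

Theorem \ref{margin} also extends the result of \cite{DST} for programs of the form \eqref{lp}. Let $\rho_P$ be the infimum of the Frobenius norms of those changes of $(A,b)$ which alter the feasibility of $Ax\le b$. Define $\rho_D$ in the same way for $(A,c)$ and the system $A^{T}y=c$, $y\ge0$. Renegar's condition number is
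\[
\mathcal C(A,b,c)=\max\{\|(A,b)\|_F/\rho_P,\ \|(A,c)\|_F/\rho_D\}.
\]

\begin{cor}\label{ren}
Under condition \eqref{pd}, with probability at least $1-\delta$,
\[
\mathcal C(A,b,c)\le Cm^6d^4(\sigma\delta)^{-2}.
\]
\end{cor}

\begin{proof}
Let $H_P$ have rows $(-a_i,b_i)$ and $(0,\dots,0,1)$, and let $H_D$ have rows $-a_i$ and $c$. Put
\begin{equation}\label{eps}
\varepsilon=10^{-8}\sigma^2\delta^2m^{-5}d^{-4},\qquad
\Omega_1=\{|\nu(H_P)|>\varepsilon,\ |\nu(H_D)|>\varepsilon\},
\end{equation}
and let $\Omega_0$ be the event that all rows of $(A,b)$ have norm at most $2$. A standard Gaussian vector $g\in\R^n$ satisfies
\begin{equation}\label{gauss}
\Pr\{\|g\|_2>2\sqrt n\}\le e^{-n/2}.
\end{equation}
Together with Theorem \ref{margin} for $n=d+1$ and $n=d$, this gives
\begin{equation}\label{good}
1-\Pr\{\Omega_0\cap\Omega_1\}\le0.12\,\delta+17me^{-pd/16}\le0.4\,\delta .
\end{equation}
The primal system is feasible if $\nu(H_P)>0$ and infeasible if $\nu(H_P)<0$. By Farkas' lemma, the dual system is infeasible if $\nu(H_D)>0$ and feasible if $\nu(H_D)<0$. Since $\nu$ is $1$-Lipschitz in the Frobenius norm, on $\Omega_0\cap\Omega_1$ we have $\rho_P,\rho_D\ge\varepsilon$ and $\mathcal C(A,b,c)\le(2\sqrt m+1)/\varepsilon$.
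\end{proof}

For $m\le d^{O(1)}$ the sparsity in Corollary \ref{ren} is optimal up to a constant factor.

\begin{prop}
Fix $\gamma<1$. Let $\E\xi_{ij}=p\le\gamma(\log d)/d$ and $\sigma\le1/(2\sqrt{d\log m})$. There are $\bar A,\bar b$ for which $\nu(A)=0$ and $\mathcal C(A,b,c)=\infty$ with probability tending to $1$ as $d\to\infty$.
\end{prop}

\begin{proof}
Take $\bar b=0$, $\bar a_i=0$ for $i\le d$, and $\bar a_i=\one/\sqrt d$ for $i>d$. Since $d(1-p)^d\to\infty$, with probability tending to $1$ some $i\le d$ has $a_i=0$ and $b_i<0$, and some column $j$ vanishes in the first $d$ rows. The other entries of the first such column are nonnegative, except with probability at most $m\exp\{-1/(2d\sigma^2)\}\le1/m$. Then $\nu(A)=0$ and $Ax\le b$ is infeasible. Adding an arbitrarily small positive number to all entries of column $j$ makes it feasible.
\end{proof}

\begin{rem}
At this sparsity the least singular value need not be polynomially large, so Theorem \ref{margin} depends on the constraints being inequalities. Take $m=d$, $\bar A=\operatorname{diag}(0,1,\dots,1)$, $\sigma=1/d$ and $\E\xi_{ij}=p=C(\log d)/d$, and put $E=A-\bar A$. With probability tending to $1$, we have $\|E\|_F\le d^{-1/3}$, and the index $1$ lies on no cycle of length at most $\ell=\lfloor\log d/(2\log(pd))\rfloor$ in the directed graph $(\xi_{ij})$. The vector $x=\sum_{k\ge0}(-\bar AE)^ke_1$ then satisfies $x_1=1$ and $\|Ax\|_2=|(Ex)_1|\le2d^{-\ell/3}$, which is smaller than any power of $d$.
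\end{rem}

\section{Proof of Theorem \ref{margin}}

The proofs for dense noise \cite{BD,DST} fix all rows but one, and use the fact that a Gaussian vector is unlikely to fall near the boundary of a given convex set \cite{Ball}. A sparse vector, in contrast, usually lies on the boundary of the half-space $\{u_1\ge0\}$. We show that it is unlikely to be near the boundary in many coordinate directions at once.

\begin{df}
Let $K\subset\R^N$ be closed and convex, $u\in K$ and $\eta>0$. The coordinate $j$ is \emph{blocked} at $u$ if $u+\eta e_j\notin K$ or $u-\eta e_j\notin K$. We denote the set of blocked coordinates by $J(K,u,\eta)$.
\end{df}

A family $\mathcal F\subset\{-1,1\}^S$ \emph{shatters} $T\subset S$ if its restriction to $T$ is all of $\{-1,1\}^T$. We need Pajor's form of the Sauer--Shelah lemma \cite{Paj}; see also \cite{ARS}.

\begin{prop}\label{pajor}
Every $\mathcal F\subset\{-1,1\}^S$ shatters at least $|\mathcal F|$ subsets of $S$.
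\end{prop}

\begin{lem}\label{boundary}
Let $U=\bar u+\sigma(\xi_jg_j)_{j\le N}$, where $\bar u$ is fixed, $g_j$ are standard Gaussian, $\xi_j$ are Bernoulli with $\E\xi_j\ge p$, and all are independent. For every closed convex $K\subset\R^N$ and all $\eta,k>0$,
\[
\Pr\{U\in K,\ |J(K,U,\eta)|\ge k\}\le16N^2\eta/\sigma+2e^{-pk/4}.
\]
\end{lem}

\begin{proof}
We may assume that $\bar u=0$, $\sigma=1$, $k\le N$ and $\eta\le1/16$. Put $\alpha=1/(16N)$, $\theta=\eta/\alpha$ and $S=\{j:\xi_j=1\}$. Call $U\in K$ \emph{regular} if $\|U\|_1\le2N$ and $U\pm\theta e_l\in K$ for all $l\in S$. A line meets $K$ in an interval. Given $\xi_l=1$ and the other coordinates, $g_l$ falls in that interval within distance $\theta$ of an endpoint with probability at most $\theta$. With \eqref{gauss} we get
\begin{equation}\label{irreg}
\Pr\{U\in K,\ U\text{ is not regular}\}\le16N^2\eta+e^{-N/2}.
\end{equation}

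For $S'\subset\{1,\dots,N\}$ let $V(S')$ be the set of all $j$ for which some $x\in\R^N$ satisfies
\begin{equation}\label{witness}
|x_j|=1,\qquad |x_l|\le\alpha\quad(l\in S'),\qquad \sup_{v\in K}\ip xv\le\frac14 .
\end{equation}
The map $V$ is deterministic, it is decreasing under inclusion, and $V(S')\cap S'=\emptyset$.

If $U$ is regular, then $J(K,U,\eta)\subset V(S)$. Indeed, let $U+s\eta e_j\notin K$ with $s=\pm1$. By separation there is $x$ with
\[
\sup_{v\in K}\ip xv<\ip xU+s\eta x_j .
\]
Taking $v=U$ shows that $sx_j>0$, and we normalize so that $sx_j=1$. Taking $v=U\pm\theta e_l$ gives $|x_l|<\alpha$ for $l\in S$. The supremum is therefore less than $2N\alpha+\eta<1/4$.

Now condition on $S$ and on $(|g_l|)_{l\le N}$, and suppose that $\|U\|_1\le2N$. Let $\mathcal F\subset\{-1,1\}^S$ be the family of sign patterns for which $U\in K$. Let $T$ be a uniformly random subset of $S$. By Proposition \ref{pajor}, conditionally,
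\[
\Pr\{U\in K\}=|\mathcal F|\,2^{-|S|}\le\Pr\{\mathcal F\text{ shatters }T\}.
\]
If $\mathcal F$ shatters $T$, then no $j\in T\cap V(S\setminus T)$ has $|g_j|\ge1/2$. For if $j$ were such an index, we could take $x$ as in \eqref{witness} for $S'=S\setminus T$, and a pattern in $\mathcal F$ which agrees on $T$ with the signs of $x$. The corresponding point $v\in K$ would satisfy
\[
\ip xv\ge|g_j|-2N\alpha\ge\frac38,
\]
contrary to \eqref{witness}.

We remove the conditioning and use $V(S)\subset V(S\setminus T)$. The probability that $U\in K$ is regular and has at least $k$ blocked coordinates is at most
\[
\Pr\bigl\{|V(S\setminus T)|\ge k,\ \text{no }j\in T\cap V(S\setminus T)\text{ has }|g_j|\ge1/2\bigr\}.
\]
Given $S\setminus T$, the set $V(S\setminus T)$ is fixed and disjoint from $S\setminus T$. For its elements $j$, the events $\{j\in T,\ |g_j|\ge1/2\}$ are conditionally independent, with probabilities at least $\frac p2\Pr\{|g_1|\ge\frac12\}\ge\frac p4$. So the last display is at most $e^{-pk/4}$. Adding \eqref{irreg} completes the proof.
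\end{proof}

\begin{proof}[Proof of Theorem \ref{margin}]
We may assume that $n\ge8$ and that the first term of the bound is less than $1$. Put
\[
\varepsilon_1=\varepsilon\sqrt n,\qquad\eta_1=8\sqrt{mn\varepsilon_1},\qquad\eta_2=8m\sqrt{m\varepsilon_1/n}.
\]
Then $\varepsilon\le1/4$, $\eta_1\le1$ and $\eta_1\eta_2=64m^2\varepsilon_1$.

We attach convex sets to the columns and to the rows of $H$. For $j\le n$ and $s=\pm1$, let $K_{j,s}$ be the set of $v\in\R^m$ with the following property. If $(a_{1j},\dots,a_{mj})$ is replaced by $v$, the resulting matrix $H'$ admits a vector $x$ with
\[
x_j=s,\qquad\|x\|_\infty\le1,\qquad H'x\ge-\varepsilon_1\one .
\]
Since $x_j$ is fixed, these conditions are linear in $(v,x)$. Hence $K_{j,s}$ is a polyhedron, and it is independent of column $j$. For $1\le i\le m$, let $K_i$ be the set of $a\in\R^n$ such that
\[
\Bigl\|a+\sum_{h\ne i}\lambda_ha_h\Bigr\|_2\le4m\varepsilon\quad\text{for some }\lambda_h\ge0\text{ with }\sum_{h\ne i}\lambda_h\le4m .
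\]
The sums run over the other rows of $H$. The set $K_i$ is compact, convex and independent of $a_i$.

Suppose that $|\nu(H)|\le\varepsilon$ and that $\|a_i\|_2\le2$ for all $i$. We claim that either some column lies in its set $K_{j,s}$ with at least $n/4$ coordinates blocked for $\eta_1$, or some row lies in its set $K_i$ with at least $n/4$ coordinates blocked for $\eta_2$.

Some unit vector $x$ satisfies $Hx\ge-\varepsilon\one$. Dividing it by $\|x\|_\infty$, we find $j,s$ such that $v=(a_{1j},\dots,a_{mj})$ lies in $K_{j,s}$. Assume that $|J(K_{j,s},v,\eta_1)|<n/4$. Let $I$ be this set of rows, together with the row $0$ if it is present. For $i\notin I$ we have $v-s\eta_1e_i\in K_{j,s}$. This yields a vector $x$ with $\|x\|_\infty\le1$, $Hx\ge-\varepsilon_1\one$ and $\ip{a_i}x\ge-\varepsilon_1+\eta_1$. Averaging these vectors, we obtain $\bar x$ with
\[
\|\bar x\|_\infty\le1,\qquad H\bar x\ge-\varepsilon_1\one,\qquad\ip{a_i}{\bar x}\ge-\varepsilon_1+\eta_1/m\quad(i\notin I).
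\]
Let $\Pi$ be the orthogonal projection onto the orthogonal complement of $\{a_i:i\in I\}$. Then $\sum_l(1-\Pi_{ll})\le|I|<n/4+1$. Hence $\Pi_{ll}\ge1/2$ for at least $n/2-2\ge n/4$ indices $l$. For each such $l$, one of the two vectors $x=\bar x\pm\frac{\eta_1}{2m}\Pi e_l$ satisfies
\begin{equation}\label{xl}
\|x\|_2\le2\sqrt n,\qquad Hx\ge-\varepsilon_1\one,\qquad|x_l|\ge\frac{\eta_1}{4m}.
\end{equation}

Next, the convex hull of the rows lies within distance $\varepsilon$ of the origin. Otherwise the direction of its nearest point would give $\nu(H)>\varepsilon$. So $\|\sum_hy_ha_h\|_2\le\varepsilon$ for some probability vector $y$. If the row $a_0$ is present, then $y_0\le\varepsilon+2(1-y_0)$, whence $y_0\le3/4$. Thus $y_i\ge1/(4m)$ for some $i\ge1$, and $a_i\in K_i$. For $x$ as in \eqref{xl} and any $a\in K_i$,
\[
\ip ax\le4m\varepsilon\cdot2\sqrt n+4m\varepsilon_1=12m\varepsilon_1 .
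\]
On the other hand,
\[
\ip{a_i+\eta_2\operatorname{sign}(x_l)e_l}x\ge-\varepsilon_1+\frac{\eta_1\eta_2}{4m}=(16m-1)\varepsilon_1>12m\varepsilon_1 .
\]
Hence $l\in J(K_i,a_i,\eta_2)$ for at least $n/4$ indices $l$, which proves the claim.

We apply Lemma \ref{boundary} with $k=n/4$ to each of the $2n+m$ sets, conditionally on the other columns or rows. Together with \eqref{gauss}, this bounds $\Pr\{|\nu(H)|\le\varepsilon\}$ by
\[
me^{-n/2}+2n\Bigl(\frac{16m^2\eta_1}\sigma+2e^{-pn/16}\Bigr)+m\Bigl(\frac{16n^2\eta_2}\sigma+2e^{-pn/16}\Bigr).
\]
Substituting $\eta_1$ and $\eta_2$ gives the stated inequality.
\end{proof}

\section{The number of pivots}

Theorem \ref{margin} controls the size of the solution of \eqref{lp}. The noise in $b$ then controls the number of pivots, and this gives Theorem \ref{whp}. For Theorem \ref{mean} the dependence on that size must be logarithmic. We achieve this by showing that all large vertices are incompressible, so that the sparse noise in $A$ acts on them at their own scale.

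\subsection{The algorithm}\label{s:alg}

Draw $Z\in\R^d$ with density $2^{-d}e^{-\|z\|_1}$, and put $u_j^\pm=1+|g_j^\pm|$ with standard Gaussian $g_j^\pm$. These variables are independent of each other and of the input. For $M\ge1$ the \emph{artificial bounds} define the box
\[
\mathcal B_M=\{x:\ -Mu_j^-\le x_j\le Mu_j^+,\ 1\le j\le d\}.
\]
For $\beta\in\{b,\,b-2\cdot\one\}$ the procedure $\mathrm{Solve}(\beta,M)$ has two phases.
\begin{itemize}
\item \emph{Phase I.} On $\{(x,t):Ax-t\one\le\beta,\ x\in\mathcal B_M\}$, follow the maximizer of $\ip Zx-Tt$ as $T$ grows from $0$ to $\infty$. For small $T>0$ it is the corner of $\mathcal B_M$ selected by the signs of $Z$, with the least feasible $t$. Stop as soon as $t\le0$, in the middle of an edge if necessary. The current $x$ then maximizes $\ip Zx$ on $P=\{x\in\mathcal B_M:Ax\le\beta\}$. If the path ends with $t>0$, the final basis minimizes $t$, the set $P$ is empty, and the procedure ends.
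\item \emph{Phase II.} On $P$, follow the maximizer of $\ip{Z+Tc}x$ as $T$ grows from $0$ to $\infty$. The final basis maximizes $\ip cx$ on $P$.
\end{itemize}
Given $A$, the right-hand sides and $Z$ have densities. Hence almost surely all vertices are nondegenerate, consecutive maximizers are adjacent, and no path repeats a basis. Each phase is thus a run of the shadow vertex rule.

The method proceeds in rounds $M=1,2,4,\dots$. In each round it runs $\mathrm{Solve}(b,M)$ and inspects the multipliers of the final basis for the final objective, which is $-t$ or $\ip cx$.
\begin{itemize}
\item If the multipliers of the artificial bounds vanish, the method stops. After Phase I the remaining multipliers are a Farkas certificate of infeasibility. After Phase II they certify that the final vertex is optimal for \eqref{lp}.
\item If they do not vanish and Phase II was reached, write the final vertex as $v+Mq$. Here $q$ solves the equations of the basis with right-hand side $0$ for the rows of $A$ and $u_j^\pm$ for the bounds. Run $\mathrm{Solve}(b-2\cdot\one,M)$ as well, and let $q'$ be its final $x$. If $y=q$ or $y=q'$ satisfies $Ay\le0$ and $\ip cy>0$, the method stops and reports unboundedness.
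\end{itemize}
In all other cases it passes to the next round.

Every answer is certified, and the method terminates. Indeed, if \eqref{lp} is infeasible or has an optimum, complementary slackness stops the method once the interior of $\mathcal B_M$ contains a minimizer of $\max_i(\ip{a_i}x-b_i)$ or an optimal point, respectively. If \eqref{lp} is unbounded, then for large $M$ Phase II is reached, and $\ip cq>0$ because some bound has a positive multiplier. Also $Aq\le0$ for large $M$, since each of the finitely many bases violating this inequality eventually becomes infeasible.

Let $\mathcal N$ be the total number of bases visited, which bounds the number of pivots. Put
\[
\Omega=\Omega_0\cap\{u_j^\pm\le2\sqrt d\ \text{ for all }j\}.
\]
The second event fails with probability at most $2de^{-d/2}$. So \eqref{pd} and \eqref{good} give
\begin{equation}\label{good2}
\Pr\{\Omega\cap\Omega_1\}\ge1-\delta/2 .
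\end{equation}

\begin{lem}\label{rounds}
On $\Omega\cap\Omega_1$ the last round has $M\le2\varepsilon^{-2}$, with $\varepsilon$ as in \eqref{eps}.
\end{lem}

\begin{proof}
We show that the method stops in any round with $M>\varepsilon^{-2}$. In such a round the ball of radius $\varepsilon^{-2}$ lies in the interior of $\mathcal B_M$.

If $\nu(H_P)<-\varepsilon$, the program is infeasible and $\max_i(\ip{a_i}x-b_i)\ge\varepsilon\|x\|_2$ for all $x$. The left side is at most $2$ at $x=0$, so its minimizers have norm at most $2/\varepsilon$. The method stops after Phase I.

If $\nu(H_P)>\varepsilon$, a unit vector $(x,x_0)$ attaining $\nu(H_P)$ gives the feasible point $x^\circ=x/x_0$, with $\|x^\circ\|_2\le1/\varepsilon$. If moreover $\nu(H_D)<-\varepsilon$, then every feasible $x$ with $\ip cx\ge\ip c{x^\circ}$ satisfies
\[
\varepsilon\|x\|_2\le\max\bigl\{\max_i\ip{a_i}x,\ -\ip cx\bigr\}\le1/\varepsilon .
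\]
So an optimal point of norm at most $\varepsilon^{-2}$ exists, and the method stops after Phase II. If instead $\nu(H_D)>\varepsilon$, there is $x'$ of norm $4/\varepsilon$ with $\ip c{x'}>0$ and $Ax'\le-4\cdot\one\le b-2\cdot\one$. Then $\ip c{q'}\ge\ip c{x'}>0$ and $Aq'\le b-2\cdot\one\le0$, and the method reports unboundedness.
\end{proof}

\subsection{Vertices of a given size}

Given the $\xi_{ij}$, the slack of row $i$ at a fixed point $x$ is Gaussian with standard deviation
\[
S_i(x)=\sigma\Bigl(1+\sum_j\xi_{ij}x_j^2\Bigr)^{1/2}.
\]
For a Borel set $W\subset\R^d$, let $\mathcal N(M,W)$ be the number of bases visited by $\mathrm{Solve}(b,M)$ and $\mathrm{Solve}(b-2\cdot\one,M)$ whose vertex has $x\in W$.

The next lemma uses the method of large multipliers and large slacks from \cite{BBHK,BH}, which builds on \cite{KS,DHa}. Since the standard deviations are now random, we give the full proof.

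\begin{lem}\label{shadow}
Let $r\ge1$, $0<s\le\min\{M,r\}$ and $W\subset[-r,r]^d$. Suppose that $\Pr\{S_i(x)<s\}\le1/(12m)$ for all $x\in W$ and all $i$. Then
\[
\E\,\mathcal N(M,W)\,\mathbb I_\Omega\le Cm^{3/2}d^3\,r/s .
\]
\end{lem}

\begin{proof}
It suffices to treat one phase of one procedure. Write its constraints as $\ip{h_i}z\le\beta_i$, where $z\in\R^D$, $D\in\{d,d+1\}$ and $1\le i\le N=m+2d\le3m$. The pairs $(h_i,\beta_i)$ are independent. In Phase I we append to $Z$ an independent coordinate with density $\frac12e^{-|t|}$. In both phases the objectives then lie on a line $\{Z+Tf:T\in\R\}$, where $f$ is deterministic and $Z$ has density $2^{-D}e^{-\|z\|_1}$. Replacing $f$ by $-f$, and losing a factor $2$, we may restrict to $T\ge0$. Put
\[
L=3\sqrt d,\qquad R=6\sqrt d\,r,\qquad\mu=\frac1{LD},\qquad\gamma=\frac s{4N^{3/2}} .
\]

Call a set $B$ of $D$ constraints \emph{admissible} if the vectors $h_i$, $i\in B$, are linearly independent with $\|h_i\|_1\le L$, and the solution $z_B$ of the corresponding equations has $x\in W$ and $\|z_B\|_\infty\le R$. On $\Omega$ every basis counted in $\mathcal N(M,W)$ is admissible, because in Phase I some row of $A$ is tight and hence $|t|\le2\sqrt d\,r+4\le R$. We say that an admissible $B$ is
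\begin{itemize}
\item \emph{met} if $Z+Tf=\sum_{i\in B}\lambda_ih_i$ for some $T\ge0$ and $\lambda_i\ge0$, and \emph{wide} if this is possible with all $\lambda_i\ge\mu$;
\item \emph{feasible} if the slacks $Y_i=\beta_i-\ip{h_i}{z_B}$, $i\notin B$, are nonnegative, and \emph{clear} if they are at least $\gamma$.
\end{itemize}
We have to count the admissible sets which are met and feasible.

Fix $B$ and condition on its constraints, which determine whether it is admissible. Suppose that it is. The vector $Z$ and the slacks $Y_i$ are conditionally independent. The set of $Z$ for which $B$ is wide is the set for which it is met, translated by the vector $\mu\sum_{i\in B}h_i$ of $\ell_1$-norm at most $1$. Hence
\begin{equation}\label{wide}
\Pr\{B\text{ is met}\}\le e\Pr\{B\text{ is wide}\}.
\end{equation}

The hazard rate of a standard Gaussian variable $g$ at $t$ is at most $\max\{t,0\}+1$, and $\Pr\{|g|\ge2\sqrt N\}\le e^{-2N}$. Therefore, for $G=g$ and for $G=|g|$,
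\begin{equation}\label{hazard}
\Pr\{G\ge t\}\le e^{1/N}\Pr\{G\ge t+u\}+e^{-2N}\qquad\bigl(t\in\R,\ 0\le u\le\gamma/s\bigr).
\end{equation}
We claim that for $i\notin B$
\begin{equation}\label{slack}
\Pr\{Y_i\ge0\}\le e^{2/N}\Pr\{Y_i\ge\gamma\}+2e^{-2N}.
\end{equation}
For an artificial bound, $Y_i$ is a constant plus $M|g|$ with $M\ge s$, so \eqref{hazard} applies. For a row of $A$, $Y_i$ has the law of $\kappa+Sg$, where $\kappa$ is a constant and $S=S_i(x)$ is independent of $g$. Whatever the sign of $\kappa$, for $0<s'<s''$ we have
\[
\Pr\{\kappa+s'g\ge0\}\le2\Pr\{\kappa+s''g\ge0\}.
\]
Since $\Pr\{S<s\}\le1/(4N)$, it follows that
\[
\Pr\{Y_i\ge0,\ S<s\}\le N^{-1}\Pr\{Y_i\ge0,\ S\ge s\}.
\]
Applying \eqref{hazard} on $\{S\ge s\}$ gives \eqref{slack}.

If $a_i'\le a_i''+\epsilon$ with $a_i'\in[0,1]$ and $a_i''\ge0$, then a product of at most $N$ terms satisfies $\prod a_i'\le\prod a_i''+N\epsilon$. Thus \eqref{slack} implies
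\[
\Pr\{B\text{ is feasible}\}\le e^2\Pr\{B\text{ is clear}\}+2Ne^{-2N}.
\]
We combine this with \eqref{wide}, remove the conditioning, and sum over at most $2^N$ sets $B$. The expected number of admissible, met and feasible sets is then at most $1+e^3\E X$, where $X$ is the number of admissible, wide and clear sets.

Let $B\ne B'$ be two of the latter, with parameters $T\le T'$, and put $\Delta=z_B-z_{B'}$. Some constraint of $B$ has slack at least $\gamma$ at $z_{B'}$, and vice versa. Hence
\[
\ip{Z+Tf}\Delta\ge\mu\gamma,\qquad-\ip{Z+T'f}\Delta\ge\mu\gamma .
\]
In particular $T<T'$. Multiplying these inequalities by $T'$ and $T$ and adding them, we get $(T'-T)\ip Z\Delta\ge(T'+T)\mu\gamma$. So the numbers $\ip Z{z_B}$ are $\mu\gamma$-separated. Their absolute values are at most $R\|Z\|_1$, and $\E\|Z\|_1=D$. Therefore
\[
\E X\le1+\frac{2RD}{\mu\gamma}\le Cm^{3/2}d^3\,r/s .\qedhere
\]
\end{proof}

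\begin{proof}[Proof of Theorem \ref{whp}]
On $\Omega$ all vertices of round $M$ have $\|x\|_\infty\le2\sqrt d\,M$. Since $S_i(x)\ge\sigma$, Lemma \ref{shadow} applies to this cube with $s=\sigma$. Summing over the rounds allowed by Lemma \ref{rounds}, we obtain
\[
\E\,\mathcal N\,\mathbb I_{\Omega\cap\Omega_1}\le\frac{Cm^{3/2}d^{7/2}}{\sigma\varepsilon^2}\le C(md)^{12}\sigma^{-5}\delta^{-4}.
\]
The theorem follows from Markov's inequality and \eqref{good2}.
\end{proof}

\subsection{Compressible vertices}

From now on we assume \eqref{pd2}, with $C_1$ large. Put
\[
k=\lceil p^{-1}\log(12m)\rceil,\qquad\tau=\frac\sigma{12m\sqrt d}.
\]
Then $k+1\le C\sqrt d/C_1\le d/4$.

\begin{df}
A vector $x\in\R^d$ is \emph{incompressible} if $|x_j|\ge\tau\|x\|_\infty$ for at least $k$ indices $j$, and \emph{compressible} otherwise.
\end{df}

This distinction comes from the study of the least singular value \cite{RV}. As in the treatment of sparse matrices by G\"otze and Tikhomirov \cite[Section 3]{GT}, a bound of order $e^{-pd/C}$ for a single vector will pay for a union over small supports. We use vertices of an auxiliary polytope in place of a net, which keeps condition \eqref{pd2} free of $\sigma$.

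\begin{lem}\label{compress}
There is an event $\Omega_2$ of probability at least $1-e^{-pd/64}$ such that the following holds on $\Omega_0\cap\Omega_2$. If $Ax-t\one\le b$ with equality in at least $d/2$ rows, and $\|x\|_\infty\ge1/\tau$, then $x$ is incompressible.
\end{lem}

\begin{proof}
Suppose that $\Omega_0$ holds and that $(x,t)$ is a counterexample. Let $I$ be its set of tight rows. Choose a set $J$ of $k$ indices containing all $j$ with $|x_j|\ge\tau\|x\|_\infty$. For $(w,v)\in\R^J\times\R$ put
\[
Y_i(w,v)=\sum_{j\in J}a_{ij}w_j-v,\qquad\eta=4\sqrt d\,\tau=\frac\sigma{3m}.
\]
At $(w,v)=(x_J,t)/\|x\|_\infty$, the value $Y_i$ differs from $(\ip{a_i}x-t-b_i)/\|x\|_\infty$ by at most $2\sqrt d\,\tau+2\tau\le\eta$. So this point belongs to the polytope
\[
\|w\|_\infty\le1,\qquad Y_i\le\eta\quad(1\le i\le m),\qquad Y_i\ge-\eta\quad(i\in I),
\]
and lies on a face where some $w_j$ equals $\pm1$. Take a vertex of this face. It is the unique solution of $k+1$ equations of the form $w_j=\pm1$ or $Y_i=\pm\eta$, and it satisfies
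\begin{equation}\label{vertex}
\|w\|_\infty=1,\qquad Y_i\le\eta\ \text{ for all }i,\qquad|Y_i|\le\eta\ \text{ for at least }d/2\text{ rows}.
\end{equation}
Let $\Omega_2$ be the event that no choice of $J$ and of $k+1$ such equations has a unique solution satisfying \eqref{vertex}.

Fix one choice, and condition on the at most $k+1$ rows occurring in the equations. This determines $(w,v)$. We may assume that $\|w\|_\infty=1$, and we pick $j$ with $|w_j|=1$. Condition also on all entries outside column $j$. In the remaining rows,
\[
Y_i=y_i+w_j\sigma\xi_{ij}g_{ij}
\]
with fixed numbers $y_i$, and these variables are independent. By \eqref{vertex}, at least $d/4$ of them must lie in $[-\eta,\eta]$.

Suppose first that $|y_i|\le\eta$ in at least $d/8$ of the remaining rows. In each of these rows $Y_i>\eta$ with probability at least $p\Pr\{g>2\eta/\sigma\}\ge p/4$. Hence \eqref{vertex} has probability at most $e^{-pd/32}$.

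Otherwise \eqref{vertex} requires $|Y_i|\le\eta$ in at least $\ell=\lceil d/8\rceil$ rows with $|y_i|>\eta$. In one such row this has probability at most $\eta/\sigma=1/(3m)$. Hence \eqref{vertex} has probability at most $\binom m\ell(3m)^{-\ell}\le e^{-pd/32}$.

By \eqref{pd2}, the number of choices is at most
\[
d^k(4m)^{k+1}\le\exp\{Cp^{-1}\log^2m\}\le\exp\{Cpd/C_1^2\}\le e^{pd/64}.
\]
A union bound completes the proof.
\end{proof}

\subsection{Incompressible vertices}

It remains to count the vertices which Lemma \ref{compress} allows.

\begin{lem}\label{round}
For every $M\ge1$,
\[
\E\,\mathcal N(M,\R^d)\,\mathbb I_{\Omega\cap\Omega_2}\le Cm^{5/2}d^{7/2}\sigma^{-2}\log(2M).
\]
\end{lem}

\begin{proof}
On $\Omega\cap\Omega_2$, every visited vertex with $\|x\|_\infty\ge1/\tau$ is incompressible. If at least $d/2$ rows of $A$ are tight, this is Lemma \ref{compress}; the shift of $b$ by $2\cdot\one$ is absorbed in $t$. Otherwise more than $d/2\ge k$ artificial bounds are tight, and the corresponding coordinates satisfy
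\[
|x_j|\ge M\ge\frac{\|x\|_\infty}{2\sqrt d}\ge\tau\|x\|_\infty .
\]
So every visited vertex lies in $W_0=[-1/\tau,1/\tau]^d$ or in one of the sets
\[
W_l=\{x\text{ incompressible}:\ 2^{l-1}\le\tau\|x\|_\infty\le2^l\},
\]
where $l\ge1$ and $2^{l-1}\le2\sqrt d\,\tau M\le M$.

We apply Lemma \ref{shadow} to $W_0$ with $r=1/\tau$ and $s=\sigma$, and to $W_l$ with $r=2^l/\tau$ and $s=\sigma2^{l-1}\le M$. Its hypothesis holds for $W_l$, because every $x\in W_l$ has $k$ coordinates of absolute value at least $2^{l-1}$, so that
\[
\Pr\{S_i(x)<s\}\le(1-p)^k\le\frac1{12m}.
\]
In all cases $r/s\le2/(\sigma\tau)=24m\sqrt d\,\sigma^{-2}$, and there are at most $C\log(2M)$ sets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
Take $\delta=64me^{-pd/16}$. By \eqref{pd2} we have $\delta\le e^{-pd/32}$, and \eqref{pd} holds with equality. Let $\Gamma=\Omega\cap\Omega_1\cap\Omega_2$. By \eqref{good2} and Lemma \ref{compress}, for $C_1\ge64C_0$,
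\begin{equation}\label{rare}
F\Pr\{\Gamma^c\}\le2Fe^{-pd/64}\le2 .
\end{equation}
Condition \eqref{pd2} implies $\log m\le\sqrt d$. So the number $\varepsilon$ in \eqref{eps} satisfies $\log(1/\varepsilon)\le Cd\log(1/\sigma)$. Lemmas \ref{rounds} and \ref{round} now give
\begin{equation}\label{ongood}
\E\,\mathcal N\,\mathbb I_\Gamma\le Cm^{5/2}d^{7/2}\sigma^{-2}\log^2(1/\varepsilon)\le C(md)^4\sigma^{-2}\log^2(1/\sigma).
\end{equation}
Random-Facet is called only if $\mathcal N\ge F$, and on any input it makes at most $F$ pivots in expectation. The expected total number of pivots is therefore at most
\[
2\,\E\min\{\mathcal N,F\}\le2\,\E\,\mathcal N\,\mathbb I_\Gamma+2F\Pr\{\Gamma^c\}.
\]
The theorem follows from \eqref{rare} and \eqref{ongood}.
\end{proof}

\end{document}
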